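\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\de}{\partial}
\newcommand{\Exp}{\mathtt{Exp}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\sLap}{\mathscr{L}}
\newcommand{\tc}{\,:\,}
\DeclareMathOperator{\spt}{supp}

\title[Isometries of Carnot--Carath\'eodory manifolds]{Isometries of Carnot--Carath\'eodory manifolds: the Myers--Steenrod theorem without equiregularity}
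\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every distance-preserving bijection between sub-Riemannian manifolds is a smooth diffeomorphism. This was known at equiregular points. Our result holds at all points, allows the rank to vary, and applies to the control distance of any smooth nonnegative quadratic Hamiltonian, provided that this distance is continuous. The proof works in the cone where the Hamiltonian is positive, and builds coordinates out of phase functions with nondegenerate Hessian. We also show that the corresponding statement for $1$-quasiconformal maps is false.
\end{abstract}

\maketitle

\section{Introduction}

Consider a connected smooth manifold $M$ of dimension $n$, together with a smooth function $H:T^*M\to[0,\infty)$ whose restriction to every fibre is a quadratic form. Following \cite{FP}, we call a Lipschitz curve $\gamma:[0,T]\to M$ \emph{subunit} if, for almost all $t$,
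\begin{equation}\label{eq:subunit}
\xi[\dot\gamma(t)]^2\le H(\xi)\qquad\forall\xi\in T^*_{\gamma(t)}M .
\end{equation}
The \emph{control distance} $d(x,y)$ is the infimum of the durations $T$ of the subunit curves from $x$ to $y$. It dominates a Riemannian distance. So, if $d$ is finite and continuous, then it is a metric inducing the topology of $M$. In this case we say that $(M,H)$ is a \emph{Carnot--Carath\'eodory manifold}.

The main examples are the \emph{sub-Riemannian manifolds}, where locally $H=\sum_j v_j\otimes v_j$ for smooth vector fields $v_j$ whose iterated brackets span every tangent space \cite{ABB}. The span of the $v_j$ need not have constant dimension. The definition also covers the subelliptic symbols of \cite{FP}, which need not be sums of squares, and infinitely degenerate symbols such as
\begin{equation}\label{eq:KS}
H(x,\xi)=\xi_1^2+e^{-2/x_1^2}\,\xi_2^2+\xi_3^2\qquad\text{on }\R^3 .
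\end{equation}

Does the metric space $(M,d)$ determine the smooth structure of $M$ and the function $H$? For positive-definite $H$ it does, by the theorem of Myers and Steenrod \cite{MS}: distance-preserving bijections between Riemannian manifolds are smooth. The classical proofs \cite{MS,Pal57} use the fact that such a map is linear in normal coordinates. Another proof uses harmonic coordinates \cite{Tay}.

When $H$ is degenerate there are no normal coordinates. The early work of Strichartz \cite{Str} and Hamenst\"adt \cite{Ham} on sub-Riemannian isometries relies on shortest paths being governed by Hamilton's equations, and this fails in general \cite{Mon}. For Carnot groups, isometries are known to be affine \cite{Ham,Kis,LDO}. The best result for manifolds is due to Capogna and Le Donne \cite{CLD}. They prove that an isometry between sub-Riemannian manifolds is smooth wherever the structure is \emph{equiregular}, that is, wherever the brackets of length at most $k$ span a subbundle for every $k$. This gives smoothness on a dense open set.

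The behaviour at the remaining, singular, points was left open. Such points occur in the simplest examples, such as the Grushin plane and the Martinet distribution. They may disconnect $M$, and they may form a set of positive measure. The proof in \cite{CLD} rests on the regularity theory of a sub-Laplacian, and it needs smooth measures that correspond to each other under the isometry. At equiregular points Popp's measure has this property, but it can blow up at the singular set: on the Grushin plane it is $|x|^{-1}\,\dd x\,\dd y$. In the case \eqref{eq:KS} even hypoellipticity is lost \cite{KS}.

Our main result answers the question for all Carnot--Carath\'eodory manifolds.

\begin{theorem}\label{thm:main}
Let $(M,H)$ and $(\tilde M,\tilde H)$ be Carnot--Carath\'eodory manifolds, with control distances $d$ and $\tilde d$. Let $f:U\to\tilde U$ be a bijection between open subsets of $M$ and $\tilde M$ such that $\tilde d(f(x),f(y))=d(x,y)$ for all $x,y\in U$.
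\begin{enumerate}[label=(\roman*)]
\item\label{en:smooth} The map $f$ is a smooth diffeomorphism, and $H(f^*\xi)=\tilde H(\xi)$ for all $\xi\in T^*\tilde U$. If the two structures are real-analytic, then so is $f$.
\item\label{en:jet} If $U$ is connected, then $f$ is determined by its value and its differential at any one point.
\item\label{en:lie} The isometry group of $(M,d)$ is a Lie group of dimension at most $n(n+1)/2$. It acts smoothly and properly on $M$, and it preserves a Riemannian metric.
\end{enumerate}
\end{theorem}

Part \ref{en:smooth} goes beyond \cite{CLD} already for bracket-generating distributions of constant rank. The same argument gives the smoothness of isometries for smooth strongly convex sub-Finsler structures (Theorem \ref{thm:finsler}). It also shows that a complete Carnot--Carath\'eodory manifold is determined by the travel times from its points to an arbitrarily small open set (Theorem \ref{thm:travel}).

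One cannot obtain Theorem \ref{thm:main} from a regularity theorem for conformal maps. Although $1$-quasiconformal maps are smooth on Carnot groups \cite{CC} and on contact manifolds \cite{CCLO}, they can fail to be differentiable at a singular point, even for polynomial vector fields on $\R^2$ (Proposition \ref{prp:conformal}).

One ingredient, the use of the nondegeneracy of the exponential map, comes from the work of Martini, M\"uller and Nicolussi Golo \cite{MMN} on spectral multipliers of sub-Laplacians. They discard the characteristic set $\{H=0\}$ and describe wave propagation in a cone where $H>0$ by a solution of the eikonal equation. They then show that the Hessian of this phase has maximal rank wherever the exponential map is nondegenerate. In this way a degenerate Hamiltonian detects all $n$ dimensions of $M$. In \cite{MMN} the rank is used in the method of stationary phase. Here we use it in the inverse function theorem.

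To see how, take first $M=\R^n$ and $E(x,y)=|x-y|^2/2$. The mixed Hessian $\de_x\de_yE$ is invertible, so suitable functions $E(\cdot,y_1),\dots,E(\cdot,y_n)$ are coordinates near any given point. An isometry carries such coordinates to coordinates of the same kind, hence it is smooth. This argument is well known in Riemannian and Finsler geometry \cite{Pet,AK}.

For degenerate $H$, the function $E=d^2/2$ is not smooth near the diagonal. However, each regular point of the exponential map at $x$ gives a smooth phase function $S$, defined near a pair $(x,y)$, with invertible mixed Hessian. It does not matter whether $x$ is singular. The difficulty is that an isometry preserves $E$, while a priori it has no relation to $S$ or to the Hamiltonian flow. We need points $y$ at which $E=S$ holds in $M$ and in $\tilde M$ simultaneously. We obtain them by showing, in Theorem \ref{thm:dense}, that for \emph{every} $x$ the identity $E=S$ holds near $(x,y)$ for an open and \emph{dense} set of points $y$ in a ball around $x$.

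For bracket-generating vector fields this density statement is due to Agrachev \cite{Agr}, who built on work of Rifford and Tr\'elat \cite{RT}; see also \cite[Chapter 11]{ABB}. In that case Theorem \ref{thm:main} follows from his theorem and the short argument of Section \ref{sec:main}, which we have not found in the literature. Agrachev's proof uses the smooth end-point map of a control system, and no such map is available for general $H$. We give a different proof, which uses neither end-point maps nor brackets. It has two new steps. First, if the exponential map were degenerate on an open set, then its image would contain a submanifold that subunit curves cannot leave. Second, a smooth function touching $E(x,\cdot)$ from below at a single point produces a whole open set of minimising covectors.

Some connectivity assumption is needed in Theorem \ref{thm:main}: for $H=\xi_1^2$ on $\R^2$, any permutation of the horizontal lines preserves $d$. We do not know whether it is enough to assume that $d$ is finite.

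\subsection*{Structure of the paper}
Section \ref{sec:exp} introduces the phase functions and proves that the exponential map is generically nondegenerate. Section \ref{sec:dist} compares the phase functions with the distance. Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}, its two variants, and the conformal counterexample.

\subsection*{Notation}
Manifolds have no boundary, and smooth means $C^\infty$. We write $\pi:T^*M\to M$ for the projection and $\theta=\xi\cdot\dd x$ for the tautological form. The open ball for $d$ is denoted by $B(x,R)$, and $E=d^2/2$. Objects attached to $(\tilde M,\tilde H)$ carry a tilde. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of the variables under consideration.

\section{The exponential map}\label{sec:exp}

In this section and the next, $(M,H)$ is a Carnot--Carath\'eodory manifold of dimension $n$.

\subsection{The Hamiltonian flow}

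Let $\Phi^t$ be the Hamiltonian flow of $H/2$. In canonical coordinates, $H(x,\xi)=\xi\cdot b(x)\xi$ for a symmetric matrix $b(x)$, and the flow is given by
\begin{equation}\label{eq:hamilton}
\dot x=b(x)\xi,\qquad \dot\xi=-\tfrac12\de_xH(x,\xi).
\end{equation}
Let $\cD_x$ be the open set of the $\xi\in T_x^*M$ for which $\Phi^1(\xi)$ is defined, and put $\Exp_x(\xi)=\pi\Phi^1(\xi)$. By homogeneity,
\begin{equation}\label{eq:hom}
\pi\Phi^t(\xi)=\Exp_x(t\xi).
\end{equation}
The function $H$ is constant along the flow, and $\zeta[\dot x]^2\le H(\zeta)H(\xi)$ for every covector $\zeta$ by the Cauchy--Schwarz inequality. Therefore
\begin{equation}\label{eq:upper}
E(x,\Exp_x(\xi))\le H(\xi)/2\qquad\forall\xi\in\cD_x .
\end{equation}
We say that $\xi\in\cD_x$ is \emph{minimising} if equality holds in \eqref{eq:upper}, and \emph{regular} if $\DD\Exp_x|_\xi$ is invertible.

\subsection{Phase functions}

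Let $\xi_0\in\cD_{x_0}$ be regular and let $y_0=\Exp_{x_0}(\xi_0)$. The map $\xi\mapsto(\pi\xi,\pi\Phi^1(\xi))$ is then a diffeomorphism from a neighbourhood $\cU$ of $\xi_0$ in $T^*M$ onto a neighbourhood of $(x_0,y_0)$ in $M\times M$. We denote its inverse by $(x,y)\mapsto\xi(x,y)$, and call
\[
S(x,y)=H(\xi(x,y))/2
\]
the \emph{phase function at $\xi_0$}. It is smooth, and it is real-analytic if $M$ and $H$ are.

\begin{lemma}\label{lem:phase}
The phase function satisfies $E\le S$ and
\begin{equation}\label{eq:dS}
\de_xS(x,y)=-\xi(x,y),\qquad \de_yS(x,y)=\Phi^1(\xi(x,y)).
\end{equation}
In particular, $S$ solves the eikonal equation $H(\de_xS)=2S$, and for each $x$ the map $y\mapsto\de_xS(x,y)\in T^*_xM$ is a local diffeomorphism.
\end{lemma}
\begin{proof}
The inequality is \eqref{eq:upper}. If $X$ is the vector field \eqref{eq:hamilton}, then $\theta[X]=H$ and $\iota_X\dd\theta=-\dd H/2$. By Cartan's formula, the Lie derivative of $\theta$ along $X$ is $\dd H/2$. Hence $(\Phi^1)^*\theta-\theta=\dd H/2$. Pulling this back by $(x,y)\mapsto\xi(x,y)$ gives \eqref{eq:dS}. Finally, $\xi(x,\cdot)$ is a local inverse of $\Exp_x$.
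\end{proof}

\subsection{Density of regular covectors}

The next lemma takes the place of the bracket-generating condition.

\begin{lemma}\label{lem:trap}
There is no nonempty submanifold $\Sigma\subset M$ of positive codimension such that $H$ vanishes on the conormal bundle of $\Sigma$.
\end{lemma}
\begin{proof}
Suppose that $\Sigma$ is such a submanifold. Near a point $o\in\Sigma$, take coordinates $(x',x'')$ in which $\Sigma=\{x''=0\}$. The functions $H(x,\dd x''_j)$ are smooth, nonnegative, and zero on $\Sigma$, so they are $O(|x''|^2)$. By \eqref{eq:subunit}, $|\dot x''|\lesssim|x''|$ along subunit curves near $o$. Gronwall's lemma shows that a subunit curve of small duration starting at $o$ stays in $\Sigma$. Thus a small ball centred at $o$ lies in $\Sigma$. This is impossible, because balls are open.
\end{proof}

\begin{proposition}\label{prp:regular}
For every $x\in M$, the regular covectors are dense in $\cD_x$.
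\end{proposition}
\begin{proof}
Suppose that some nonempty open subset of $\cD_x$ contains no regular covector. Near a point of this subset where the rank of $\DD\Exp_x$ is largest, the rank is a constant $k<n$. By the constant rank theorem, there is a nonempty open set $\mathscr V\subset\cD_x$ such that $\Sigma=\Exp_x(\mathscr V)$ is a $k$-dimensional submanifold and $\Exp_x:\mathscr V\to\Sigma$ is a submersion.

Let $\xi\in\mathscr V$, let $y=\Exp_x(\xi)$, and let $\zeta\in T^*_yM$ annihilate $T_y\Sigma$. We use canonical coordinates over a neighbourhood of $y$. Since $\Phi^1$ is symplectic, the space
\[
\Lambda=\DD\Phi^1|_\xi\,[T_\xi(T_x^*M)]
\]
is Lagrangian, and it projects onto $T_y\Sigma$. The vertical vector $(0,\zeta)$ is therefore symplectically orthogonal to $\Lambda$, so it belongs to $\Lambda$. Choose $\eta\in T_x^*M$ with $\DD\Phi^1|_\xi[\eta]=(0,\zeta)$, and for $t$ near $1$ write
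\[
\de_s|_{s=0}\,\Phi^t(\xi+s\eta)=(J(t),K(t)).
\]
Then $J(1)=0$ and $K(1)=\zeta$. Linearising \eqref{eq:hamilton} gives $\dot J(1)=b(y)\zeta$.

Let $\varphi$ be a smooth function near $y$ that vanishes on $\Sigma$ and has $\dd\varphi|_y=\zeta$. By \eqref{eq:hom}, $\pi\Phi^t(\xi+s\eta)\in\Sigma$ for $(t,s)$ near $(1,0)$. Hence $\dd\varphi[J(t)]=0$ for $t$ near $1$. Differentiating at $t=1$ and using $J(1)=0$, we get
\[
0=\zeta\cdot\dot J(1)=\zeta\cdot b(y)\zeta=H(\zeta).
\]
So $H$ vanishes on the conormal bundle of $\Sigma$, contrary to Lemma \ref{lem:trap}.
\end{proof}

\section{Points of smoothness of the distance}\label{sec:dist}

Let $r(x)\in(0,\infty]$ be the supremum of the radii of the compact closed balls centred at $x$, and put $M_x=B(x,r(x))$. Since $r(x')\ge r(x)-d(x,x')$, the set $\{(x,y)\tc y\in M_x\}$ is open. If the length space $(M,d)$ is complete, then all closed balls are compact and $M_x=M$.

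\subsection{Supporting functions}

For structures given by vector fields, the following lemma is contained in \cite{RT}. We prove it for general $H$ by Riemannian approximation.

\begin{lemma}\label{lem:support}
Let $y\in M_x$, let $\psi$ be smooth near $y$, and suppose that $E(x,\cdot)-\psi$ has a local minimum at $y$. Then $\dd\psi|_y=\Phi^1(\xi)$ for a minimising covector $\xi\in\cD_x$.
\end{lemma}
\begin{proof}
After subtracting $|\cdot-y|^2$ from $\psi$ in a chart, we may assume that the minimum is strict. Fix $R$ with $d(x,y)<R<r(x)$. Choose $\chi\in C_c^\infty(M)$ with values in $[0,1]$ and equal to $1$ on $B(x,R)$. Let $G$ be the cometric of a complete Riemannian metric, and set
\[
H_\epsilon=\chi H+\epsilon G,\qquad 0\le\epsilon\le1.
\]
Let $d_\epsilon$ be the control distance of $H_\epsilon$; the distance $d_0$ may take infinite values. For $\epsilon>0$, $H_\epsilon$ is the cometric of a Riemannian metric $g_\epsilon$, which is complete because $H_\epsilon\lesssim G$. Moreover $d_0(x,\cdot)=d(x,\cdot)$ on $B(x,R)$, since subunit curves from $x$ of duration less than $R$ stay in $B(x,R)$.

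We claim that $d_\epsilon(x,z)$ increases to $d_0(x,z)$ as $\epsilon\downarrow0$, for $z\in B(x,R)$. It increases to some $T\le d_0(x,z)$. For each $\epsilon>0$ there is an $H_\epsilon$-subunit curve from $x$ to $z$ defined on $[0,T]$. By the Arzel\`a--Ascoli theorem, these curves converge uniformly along a sequence $\epsilon\to0$. The limit is $1$-Lipschitz for every $d_\delta$ with $\delta>0$. At each point of differentiability it therefore satisfies \eqref{eq:subunit} for every $H_\delta$, and hence for $H_0$. So $d_0(x,z)\le T$, as claimed. By Dini's theorem, the convergence is locally uniform on $B(x,R)$.

It follows that $d_\epsilon(x,\cdot)^2/2-\psi$ has local minima at points $y_\epsilon\to y$. Let $\gamma_\epsilon:[0,1]\to M$ be a shortest $g_\epsilon$-geodesic from $x$ to $y_\epsilon$. Its cotangent lift $\lambda_\epsilon$ is a trajectory of the Hamiltonian $H_\epsilon/2$. The curve $\gamma_\epsilon$ minimises
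\[
\frac12\int_0^1 g_\epsilon(\dot\gamma,\dot\gamma)\,\dd t-\psi(\gamma(1))
\]
among the curves that start at $x$ and end near $y_\epsilon$. By the first variation formula,
\begin{equation}\label{eq:transv}
\lambda_\epsilon(1)=\dd\psi|_{y_\epsilon},\qquad\text{and so}\qquad H_\epsilon(\dd\psi|_{y_\epsilon})=d_\epsilon(x,y_\epsilon)^2 .
\end{equation}
In the limit, $H(\dd\psi|_y)=d(x,y)^2$.

The flow of $H_0/2$ is complete. Indeed, a nonnegative $C^2$ function $h$ satisfies $|\nabla h|^2\lesssim\|h\|_{C^2}\,h$ on compact subsets of its domain. In charts this gives $|\de_xH_0|\lesssim|\xi|\sqrt{H_0}$, and also $|\de_\xi H_0|\lesssim\sqrt{H_0}$. Hence $|\frac{\dd}{\dd t}G|\lesssim\sqrt{H_0}\,G$ along the flow. Since $H_0$ is conserved and $\chi$ has compact support, no trajectory escapes in finite time.

By \eqref{eq:transv} and continuous dependence on parameters, $\lambda_\epsilon$ converges on $[0,1]$ to the trajectory $\lambda$ of $H_0/2$ with $\lambda(1)=\dd\psi|_y$. In particular $\pi\lambda(0)=x$. Since $H_0\le H$, we have $d(x,\pi\lambda(t))\le t\,d(x,y)<R$. So $\lambda$ stays in the open set where $H_0=H$, and $\xi=\lambda(0)$ has the required properties.
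\end{proof}

\subsection{Density of smooth points}

\begin{definition}
A point $y\in M_x$ is a \emph{smooth point for $x$} if $y=\Exp_x(\xi_0)$ for a regular covector $\xi_0$ whose phase function coincides with $E$ on a neighbourhood of $(x,y)$ in $M\times M$. We write $\Sm_x$ for the set of these points.
\end{definition}

\begin{theorem}\label{thm:dense}
For every $x\in M$, the set $\Sm_x$ is open and dense in $M_x$.
\end{theorem}
\begin{proof}
Openness is clear from the definition. Let $W$ be an open coordinate ball whose closure is a compact subset of $M_x$ and of the chart. We show that $W$ meets $\Sm_x$.

\emph{Step 1: an open set of minimising covectors.}
Let $o$ be the centre of $W$, and let $\psi(y)=-C|y-o|^2$. For large $C$, the minimum of $E(x,\cdot)-\psi$ over $\overline W$ is attained at a point $y_0\in W$. Let $\xi_0$ be given by Lemma \ref{lem:support}. For $\xi\in T_x^*M$ near $\xi_0$, write $\Phi^1(\xi)=(Y(\xi),P(\xi))$ in canonical coordinates. For $c>0$ and $a\in\R^n$, define
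\begin{gather*}
\psi_{c,a}(y)=\psi(y)-\tfrac c2|y-y_0|^2+a\cdot y,\\
F_c(\xi)=P(\xi)-\nabla\psi(Y(\xi))+c\,(Y(\xi)-y_0).
\end{gather*}
Then $F_c(\xi_0)=0$, and $\Phi^1(\xi)$ lies on the graph of $\dd\psi_{c,a}$ if and only if $F_c(\xi)=a$.

We have $\DD F_c|_{\xi_0}=Q+cA$, where
\[
A=\DD Y|_{\xi_0},\qquad Q=\DD P|_{\xi_0}-\nabla^2\psi(y_0)\,A .
\]
The map $(Y,P)$ is a Lagrangian immersion. So $A$ and $Q$ have no common kernel, and $A^TQ$ is symmetric. Consequently
\[
(Q+iA)^*(Q+iA)=Q^TQ+A^TA
\]
is positive definite, and the polynomial $c\mapsto\det(Q+cA)$ does not vanish at $c=i$. Fix $c>0$ which is not one of its roots. Then $F_c$ has a local inverse $F_c^{-1}$ with $F_c^{-1}(0)=\xi_0$.

The function $E(x,\cdot)-\psi_{c,0}$ attains its minimum over $\overline W$ only at $y_0$. If $y_a$ is a minimum point of $E(x,\cdot)-\psi_{c,a}$ over $\overline W$, it follows that $y_a\to y_0$ as $a\to0$. For small $a$, Lemma \ref{lem:support} gives a minimising covector $\xi_a\in\cD_x$ with $\Phi^1(\xi_a)=\dd\psi_{c,a}|_{y_a}$. The right-hand side tends to $\Phi^1(\xi_0)$, so $\xi_a\to\xi_0$ by continuity of the flow. Since $F_c(\xi_a)=a$, we conclude that $\xi_a=F_c^{-1}(a)$ for all small $a$. Thus every covector in a neighbourhood of $\xi_0$ in $T_x^*M$ is minimising.

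\emph{Step 2: a regular minimising covector.}
By Proposition \ref{prp:regular}, the interior of this neighbourhood contains a regular covector $\xi_1$ with $y_1=\Exp_x(\xi_1)\in W$. Let $S$ be the phase function at $\xi_1$, and let $\cU\subset T^*M$ be the neighbourhood of $\xi_1$ used to define it. All covectors in $T_x^*M$ near $\xi_1$ are minimising. Hence $E(x,\cdot)=S(x,\cdot)$ on a small closed coordinate ball $W_1\subset W$ centred at $y_1$.

\emph{Step 3: moving the base point.}
For $(x',y')$ near $(x,y_1)$, consider on $W_1$ the function
\[
h(z)=E(x',z)-S(x',z)+|z-y'|^2 ,
\]
and let $z'$ be a point where it attains its minimum. As $(x',y')\to(x,y_1)$, the function $h$ converges uniformly to $|\cdot-y_1|^2$, so $z'\to y_1$. Eventually $z'$ lies in the interior of $W_1$ and in $M_{x'}$. Lemma \ref{lem:support} then gives a minimising covector $\xi'\in\cD_{x'}$ with
\[
\Phi^1(\xi')=\bigl(z',\,\de_yS(x',z')-2(z'-y')\bigr).
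\]
By \eqref{eq:dS}, this tends to $\Phi^1(\xi_1)$. So $\xi'\in\cU$ when $(x',y')$ is close enough to $(x,y_1)$, and then $\xi'=\xi(x',z')$. Since $\xi'$ is minimising, $E(x',z')=S(x',z')$. Therefore
\[
E(x',y')-S(x',y')=h(y')\ge h(z')=|z'-y'|^2\ge0 .
\]
The opposite inequality holds by Lemma \ref{lem:phase}. Hence $E=S$ near $(x,y_1)$, that is, $y_1\in\Sm_x$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\subsection{Distance coordinates}

We state the central step so that the reference points may lie far from the point under study.

\begin{proposition}\label{prp:coordinates}
Let $(M,H)$ and $(\tilde M,\tilde H)$ be Carnot--Carath\'eodory manifolds. Let $f:V\to\tilde V$ be a homeomorphism between open subsets of $M$ and $\tilde M$, let $x\in V$, and let $\tilde x=f(x)$. Suppose that there is a homeomorphism $\phi:W\to\tilde W$ between nonempty open subsets of $M_x$ and $\tilde M_{\tilde x}$ such that
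\begin{equation}\label{eq:match}
\tilde E(f(z),\phi(y))=E(z,y)\qquad\forall z\in V,\ y\in W.
\end{equation}
Then $f$ is a smooth diffeomorphism near $x$, and $H(f^*\xi)=\tilde H(\xi)$ for all $\xi\in T^*_{\tilde x}\tilde M$. If the structures are real-analytic, then $f$ is real-analytic near $x$.
\end{proposition}
\begin{proof}
By Theorem \ref{thm:dense}, both $W\cap\Sm_x$ and $\phi^{-1}(\tilde W\cap\tilde\Sm_{\tilde x})$ are open and dense in $W$. So their intersection $W_0$ is open and nonempty. By Lemma \ref{lem:phase}, the covectors
\[
\eta(y)=\dd\bigl(\tilde E(\cdot,\phi(y))\bigr)|_{\tilde x},\qquad y\in W_0,
\]
fill an open subset of $T^*_{\tilde x}\tilde M$. Choose $y_1,\dots,y_{\tilde n}\in W_0$, where $\tilde n=\dim\tilde M$, so that the $\eta(y_j)$ form a basis. Then
\[
\tilde\kappa=\bigl(\tilde E(\cdot,\phi(y_j))\bigr)_{j=1}^{\tilde n}
\]
is a smooth chart near $\tilde x$. The map $\kappa=(E(\cdot,y_j))_{j=1}^{\tilde n}$ is smooth near $x$, because $y_j\in\Sm_x$. By \eqref{eq:match} and the continuity of $f$, we have $f=\tilde\kappa^{-1}\circ\kappa$ near $x$. So $f$ is smooth near $x$, and it is real-analytic if the phase functions are. The same argument applies to $f^{-1}$.

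Differentiating \eqref{eq:match} at $z=x$ gives $f^*\eta(y)=\de_xE(x,y)$ for $y\in W_0$. The eikonal equations on $M$ and $\tilde M$ now give
\[
H(f^*\eta(y))=2E(x,y)=2\tilde E(\tilde x,\phi(y))=\tilde H(\eta(y)).
\]
Two quadratic forms that agree on a nonempty open set are equal.
\end{proof}

\subsection{Isometries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $f$ is a homeomorphism. Given $x\in U$, apply Proposition \ref{prp:coordinates} with $V=U$, with $W$ a small ball centred at $x$, and with $\phi=f|_W$. This proves \ref{en:smooth}.

By \ref{en:smooth}, the cotangent lift of $f$ intertwines the two Hamiltonian flows. Hence
\[
f(\Exp_x(\xi))=\widetilde{\Exp}_{f(x)}\bigl(\xi\circ(\DD f|_x)^{-1}\bigr)
\]
whenever $\Exp_x(t\xi)\in U$ for $0\le t\le1$. By \eqref{eq:upper}, this condition holds for all $\xi\in\cD_x$ with $H(\xi)$ small enough. By Theorem \ref{thm:dense}, the images of these covectors are dense in a ball centred at $x$. So $f(x)$ and $\DD f|_x$ determine $f$ near $x$. The set where two isometries agree to first order is thus open as well as closed, and \ref{en:jet} follows.

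For \ref{en:lie} we use three classical facts. The isometry group of a connected locally compact metric space, with the compact-open topology, is locally compact and acts continuously and properly (van Dantzig and van der Waerden; see \cite[Chapter I, \S4]{KN}). A locally compact group that acts continuously and effectively on a connected manifold by smooth diffeomorphisms is a Lie group, and the action is smooth \cite{BM}, \cite[Chapter V]{MZ}. A smooth proper action of a Lie group preserves a Riemannian metric \cite{Pal61}. By \ref{en:smooth}, these apply in turn to the isometry group of $(M,d)$. By \ref{en:jet}, the group acts freely on the bundle of orthonormal frames of the invariant metric, which has dimension $n(n+1)/2$.
\end{proof}

\subsection{Travel times}

In Riemannian inverse problems, a manifold is recovered from the unlabelled family of its distance functions, restricted to an observation set. This device goes back to Kurylev; see \cite{KKL,HLOS}. It remains valid in our setting.

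\begin{theorem}\label{thm:travel}
Let $(M,H)$ and $(\tilde M,\tilde H)$ be complete Carnot--Carath\'eodory manifolds. Let $\phi:W\to\tilde W$ be a homeomorphism between nonempty open subsets such that
\[
\{d(x,\cdot)|_W\tc x\in M\}=\{\tilde d(\tilde x,\phi(\cdot))\tc\tilde x\in\tilde M\}.
\]
Then $\phi$ extends to a smooth isometry of $M$ onto $\tilde M$.
\end{theorem}
\begin{proof}
The function $d(x,\cdot)|_W$ determines $x$. Indeed, as in Step 1 of the proof of Theorem \ref{thm:dense}, some smooth $\psi$ makes $E(x,\cdot)-\psi$ have a local minimum at a point $y\in W$. Then $x=\pi\Phi^{-1}(\dd\psi|_y)$ by Lemma \ref{lem:support}. The same is true on $\tilde M$. So there is a bijection $f:M\to\tilde M$ that satisfies \eqref{eq:match} with $V=M$.

If $x_k\to x$, then $(f(x_k))$ is bounded by \eqref{eq:match}, hence precompact. Each of its limit points has the same distance function on $\tilde W$ as $f(x)$, and so equals $f(x)$. Thus $f$ is continuous, and so is $f^{-1}$. By Proposition \ref{prp:coordinates}, $f$ is a diffeomorphism that carries $H$ to $\tilde H$. In particular it is an isometry. Taking $z=y$ in \eqref{eq:match} gives $f|_W=\phi$.
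\end{proof}

The data in Theorem \ref{thm:travel} can be read off from waves. Let $M$ be compact, let $H=\sum_jv_j\otimes v_j$ with $v_1,\dots,v_r$ bracket-generating, and let $\sLap=\sum_jv_j^*v_j$, with adjoints taken for a smooth positive measure. By subellipticity, $\cos(t\sqrt{\sLap})$ acts on $C^\infty(M)$ and on distributions. So $u_x(t,\cdot)=\cos(t\sqrt{\sLap})\delta_x$ defines a distribution on $\R\times M$.

\begin{corollary}
For all $x,y\in M$,
\[
d(x,y)=\min\{t\ge0\tc(t,y)\in\spt u_x\}.
\]
Hence, for any nonempty open $W\subset M$, the set $\{u_x|_{\R\times W}\tc x\in M\}$ determines $(M,H)$ up to a smooth isometry.
\end{corollary}
\begin{proof}
By finite propagation speed \cite{Mel}, $\spt u_x\subset\{(t,y)\tc d(x,y)\le|t|\}$. The wave front set of $u_x$ lies in $\{\tau^2=H(\xi)\}$, and the restriction of $u_x$ to $t=0$ is $\delta_x$. Let $\xi\in T_x^*M$ satisfy $H(\xi)=1$. By the rule for wave front sets of restrictions \cite[\S8.2]{Hor}, one of the two points $(0,x;\pm1,\xi)$ is in the wave front set of $u_x$. This set is invariant under the bicharacteristic flow \cite[Theorem 26.1.1]{Hor}, and $u_x$ is even in $t$. Therefore $(t,\Exp_x(t\xi))\in\spt u_x$ for all $t$. In particular $(d(x,y),y)\in\spt u_x$ for $y\in\Sm_x\setminus\{x\}$, and by Theorem \ref{thm:dense} for all $y$. The last assertion follows from Theorem \ref{thm:travel}.
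\end{proof}

\subsection{Sub-Finsler structures}

Only the cone $\{H>0\}$ is needed for the construction of distance coordinates, so $H$ need not be smooth outside it. Let $v_1,\dots,v_r$ be smooth vector fields on $M$, and let $N(x,\cdot)$ be a norm on $\R^r$ for each $x$. Assume that $N$ is smooth on $M\times(\R^r\setminus\{0\})$, and that the Hessian of $N(x,\cdot)^2$ is positive definite away from $0$. Put
\begin{equation}\label{eq:finsler}
H(x,\xi)=N\bigl(x,(\xi[v_1],\dots,\xi[v_r])\bigr)^2,
\end{equation}
and define $d$ by means of \eqref{eq:subunit}.

\begin{theorem}\label{thm:finsler}
Let $H$ and $\tilde H$ be of the form \eqref{eq:finsler}, with finite and continuous control distances. Then every distance-preserving bijection between open subsets of $M$ and $\tilde M$ is a smooth diffeomorphism.
\end{theorem}
\begin{proof}
We restrict $\Phi^t$ and $\Exp_x$ to $\{H>0\}$, where $H$ is smooth, and go through the preceding steps. Formulas \eqref{eq:hom} and \eqref{eq:upper} and Lemma \ref{lem:phase} use only that $\sqrt H$ is a seminorm on each fibre. In Lemma \ref{lem:trap}, the smooth functions $v_kx_j''$ vanish on $\Sigma$, so again $H(x,\dd x_j'')=O(|x''|^2)$. The proof of Proposition \ref{prp:regular} gives $\de_\xi^2H[\zeta,\zeta]=0$ at $\Phi^1(\xi)$. By the assumption on $N$, this forces $\zeta[v_k]=0$ for all $k$, and so $H(\zeta)=0$.

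Next we prove Lemma \ref{lem:support} for $y\ne x$. The subunit curves are those with $\dot\gamma=\sum_ku_kv_k$ and $N^*(\gamma,u)\le1$, where $N^*$ is the dual norm. Since $y\in M_x$, a shortest one from $x$ to $y$ exists, by the Arzel\`a--Ascoli theorem and weak compactness of the controls. Reparametrised on $[0,1]$, it minimises
\[
\frac12\int_0^1N^*(\gamma,u)^2\,\dd t-\psi(\gamma(1))
\]
among the trajectories that start at $x$ and end near $y$. The end-point is free, so the Pontryagin maximum principle \cite[Chapter 12]{AS} holds in normal form, with a costate $\lambda$ satisfying $\lambda(1)=\dd\psi|_y$. The maximised Hamiltonian is $H/2$, and $H(\lambda)=N^*(\gamma,u)^2=d(x,y)^2>0$. So $\lambda(t)=\Phi^t(\lambda(0))$, and $\lambda(0)$ is minimising.

The proof of Theorem \ref{thm:dense} is now unchanged, provided we take $x\notin\overline W$. So is the first paragraph of the proof of Proposition \ref{prp:coordinates}, which gives the result.
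\end{proof}

\subsection{Conformal maps}

Suppose that $f$ is a homeomorphism between open sets such that, for every $z$,
\begin{equation}\label{eq:conf}
\lim_{z'\to z}\frac{d(f(z),f(z'))}{d(z,z')}\quad\text{exists in }(0,\infty).
\end{equation}
Then the metric dilatation of $f$ equals $1$ at every point, that is, $f$ is $1$-quasiconformal. This does not imply smoothness.

\begin{proposition}\label{prp:conformal}
On $\R^2$, let $H=X\otimes X+Y\otimes Y$, where
\[
X=\de_x,\qquad Y=(x^2+y^2)\,\de_y-2xy\,\de_x .
\]
These vector fields are bracket-generating. There is a homeomorphism between neighbourhoods of the origin that satisfies \eqref{eq:conf} everywhere and is not differentiable at the origin.
\end{proposition}
\begin{proof}
We have $[X,[X,Y]]=2\de_y$. Put
\[
\rho=x^2+y^2,\qquad s=x^3/3+xy^2,\qquad w=s+iy .
\]
Then $w:\R^2\to\C$ is a homeomorphism, $Xw=\rho$ and $Yw=i\rho$. Away from the origin, $w$ is therefore a smooth coordinate, and the structure is Riemannian with length element $\rho^{-1}|\dd w|$.

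Since $|s|\le\rho^{3/2}$, the length element is at most $|s|^{-2/3}|\dd w|$. Two points whose $w$-coordinates are at distance $\delta$ can be joined by three segments of Euclidean length at most $2\delta$ in the $w$-plane. The first and the last are parallel to the real axis, so they follow $X$. The second is parallel to the imaginary axis and lies in $\{|s|\ge\delta\}$. This gives
\begin{equation}\label{eq:holder}
d(z,z')\lesssim|w(z)-w(z')|^{1/3}.
\end{equation}
On the other hand $|x|^3\le3|s|$, so $\rho\lesssim|w|^{2/3}$ for $|w|\le1$. Along subunit curves $|\dot w|\le\rho$. Hence, for $|w(z)|\le1$,
\begin{equation}\label{eq:lower}
|w(z)|^{1/3}\lesssim d(0,z).
\end{equation}

Define $f$ on $\{|w|<1/2\}$ by $w\circ f=w+w^2$. It is a homeomorphism onto an open set and fixes the origin. Elsewhere it is a smooth conformal diffeomorphism, so \eqref{eq:conf} holds for $z\neq0$. By \eqref{eq:holder} and \eqref{eq:lower},
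\[
d(z,f(z))\lesssim|w(z)|^{2/3}\lesssim d(0,z)^2 .
\]
So the limit in \eqref{eq:conf} at the origin equals $1$.

Finally, $f(0,y)=(a(y),y)$, where $a(y)^3/3+a(y)y^2=-y^2$. If $f$ were differentiable at the origin, we would have $a(y)=O(|y|)$. The left-hand side would then be $O(|y|^3)$, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agr} A. Agrachev, \emph{Any sub-Riemannian metric has points of smoothness}, Dokl. Math. \textbf{79} (2009), 45--47.

\bibitem{ABB} A. Agrachev, D. Barilari and U. Boscain, \emph{A comprehensive introduction to sub-Riemannian geometry}, Cambridge University Press, 2020.

\bibitem{AS} A. Agrachev and Yu. Sachkov, \emph{Control theory from the geometric viewpoint}, Springer, 2004.

\bibitem{AK} B. Aradi and D. Cs. Kert\'esz, \emph{Isometries, submetries and distance coordinates on Finsler manifolds}, Acta Math. Hungar. \textbf{143} (2014), 337--350.

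\bibitem{BM} S. Bochner and D. Montgomery, \emph{Locally compact groups of differentiable transformations}, Ann. of Math. (2) \textbf{47} (1946), 639--653.

\bibitem{CCLO} L. Capogna, G. Citti, E. Le Donne and A. Ottazzi, \emph{Conformality and $Q$-harmonicity in sub-Riemannian manifolds}, J. Math. Pures Appl. \textbf{122} (2019), 67--124; arXiv:1603.05548.

\bibitem{CC} L. Capogna and M. Cowling, \emph{Conformality and $Q$-harmonicity in Carnot groups}, Duke Math. J. \textbf{135} (2006), 455--479.

\bibitem{CLD} L. Capogna and E. Le Donne, \emph{Smoothness of subRiemannian isometries}, Amer. J. Math. \textbf{138} (2016), 1439--1454; arXiv:1305.5286.

\bibitem{FP} C. Fefferman and D. H. Phong, \emph{Subelliptic eigenvalue problems}, Conference on harmonic analysis in honor of Antoni Zygmund, Wadsworth, 1983, 590--606.

\bibitem{Ham} U. Hamenst\"adt, \emph{Some regularity theorems for Carnot--Carath\'eodory metrics}, J. Differential Geom. \textbf{32} (1990), 819--850.

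\bibitem{HLOS} T. Helin, M. Lassas, L. Oksanen and T. Saksala, \emph{Correlation based passive imaging with a white noise source}, J. Math. Pures Appl. \textbf{116} (2018), 132--160.

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I--IV}, Springer, 1983--1985.

\bibitem{KKL} A. Katchalov, Y. Kurylev and M. Lassas, \emph{Inverse boundary spectral problems}, Chapman \& Hall/CRC, 2001.

\bibitem{Kis} I. Kishimoto, \emph{Geodesics and isometries of Carnot groups}, J. Math. Kyoto Univ. \textbf{43} (2003), 509--522.

\bibitem{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of differential geometry I}, Interscience, 1963.

\bibitem{KS} S. Kusuoka and D. Stroock, \emph{Applications of the Malliavin calculus II}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{32} (1985), 1--76.

\bibitem{LDO} E. Le Donne and A. Ottazzi, \emph{Isometries of Carnot groups and sub-Finsler homogeneous manifolds}, J. Geom. Anal. \textbf{26} (2016), 330--345.

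\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. \textbf{25} (2023), 785--843; arXiv:1812.02671.

\bibitem{Mel} R. Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, Hyperbolic equations and related topics (Katata/Kyoto, 1984), Academic Press, 1986, 181--192.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{Mon} R. Montgomery, \emph{Abnormal minimizers}, SIAM J. Control Optim. \textbf{32} (1994), 1605--1620.

\bibitem{MS} S. B. Myers and N. E. Steenrod, \emph{The group of isometries of a Riemannian manifold}, Ann. of Math. (2) \textbf{40} (1939), 400--416.

\bibitem{Pal57} R. S. Palais, \emph{On the differentiability of isometries}, Proc. Amer. Math. Soc. \textbf{8} (1957), 805--807.

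\bibitem{Pal61} R. S. Palais, \emph{On the existence of slices for actions of non-compact Lie groups}, Ann. of Math. (2) \textbf{73} (1961), 295--323.

\bibitem{Pet} P. Petersen, \emph{Riemannian geometry}, 3rd ed., Springer, 2016.

\bibitem{RT} L. Rifford and E. Tr\'elat, \emph{Morse--Sard type results in sub-Riemannian geometry}, Math. Ann. \textbf{332} (2005), 145--159.

\bibitem{Str} R. S. Strichartz, \emph{Sub-Riemannian geometry}, J. Differential Geom. \textbf{24} (1986), 221--263; corrections, ibid. \textbf{30} (1989), 595--596.

\bibitem{Tay} M. Taylor, \emph{Existence and regularity of isometries}, Trans. Amer. Math. Soc. \textbf{358} (2006), 2415--2423.

\end{thebibliography}

\end{document}
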